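\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Time periodic solutions for the gravitational Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every King model, and every isotropic polytrope with exponent in $(0,\frac72)$, is a limit of pulsating galaxies. These are exact time periodic solutions of the nonlinear Vlasov--Poisson system. They are spherically symmetric, Lipschitz and compactly supported, and their spatial density is smooth and non constant in time. The distribution function is written as a superposition of planar patches, and the bifurcation takes place at the largest eigenvalue of a self--adjoint compact operator with positive kernel. Resonances between the stars and the pulsation are avoided by placing the boundaries of the patches on invariant tori. We also prove that the radial period in these models increases strictly with the energy.
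\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A galaxy in which collisions are negligible is described by the gravitational Vlasov--Poisson system
\begin{equation}\label{VP}
\left\{\begin{array}{l}
\partial_tf+v\cdot\nabla_xf-\nabla_xU\cdot\nabla_vf=0,\qquad (t,x,v)\in\R\times\R^3\times\R^3,\\[2pt]
\Delta U=4\pi\rho,\qquad \rho=\int_{\R^3}f\,dv,\qquad \lim_{|x|\to\infty}U=0 .
\end{array}\right.
\end{equation}
A spherically symmetric solution depends only on $t$, $r=|x|$, $w=x\cdot v/r$ and $L=|x\times v|^2$. The system then becomes
\begin{equation}\label{VPr}
\partial_tf+w\,\partial_rf+\Big(\frac L{r^3}-\frac{m(t,r)}{r^2}\Big)\partial_wf=0,\qquad
m(t,r)=4\pi^2\int_0^r\!\!\iint f\,dw\,dL\,dr' .
\end{equation}
The classical equilibria have the form $f_0=\Phi(E_0-E)$, where $E=\frac12|v|^2+U_0(x)$. The main examples are the polytropes $\Phi(y)=y_+^\kappa$, $0<\kappa<\frac72$, and the King models $\Phi(y)=(e^y-1)_+$. They are compactly supported and orbitally stable, see \cite{GR,HRS,LMR} and the references therein.

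Whether a stable galaxy can oscillate forever is an old question in astrophysics, see \cite[Section 5.5.3]{BT}. Louis and Gerhard \cite{LG} built a numerical model of such an oscillation. Ramming and Rein \cite{RR} observed apparently periodic solutions near polytropes and King models, and posed the problem of understanding them rigorously; see also \cite{St}. To our knowledge, the only exact pulsating solutions found so far are those of Kurth \cite{Ku} and their variants. Kurth's solutions rely on a homogeneous ball, inside which the equations of motion are linear, and their distribution function is unbounded. The relative equilibria of \cite{CPD} are of a different kind, since they consist of several distant components in rigid rotation.

Near the classical equilibria, the rigorous results on oscillations concern the linearized system. Following Mathur \cite{Ma}, Had\v zi\'c, Rein and Straub \cite{HRS} and Kunze \cite{Kun} obtained a Birman--Schwinger criterion for the existence of an eigenvalue below the essential spectrum. For small shells around a point mass, a dichotomy between linear oscillation and linear damping is proved in \cite{HRSS}. More is known for one--dimensional plasmas near homogeneous states. There Lin and Zeng \cite{LZ} found traveling waves in every low regularity neighborhood of an equilibrium, and periodic and quasi--periodic patches were constructed in \cite{Ro,FR}.

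In this paper we construct nonlinear pulsations near all the polytropes and King models above. Our starting point is the method of Garc\'ia, Hmidi and Mateu \cite{GHM} for the 3D quasi--geostrophic model. They view a vortex as a continuum of interacting planar patches, and reduce each Fourier mode of the linearized problem to a self--adjoint compact operator with positive kernel. Its largest eigenvalue is simple, increases with the frequency, and blows up at the edge of the continuous spectrum. So it takes the value one, and a branch bifurcates there.

Equation \eqref{VPr} has the same layered structure, with $L$ in the role of the vertical variable. We look for solutions of the form
$$
f(t,r,w,L)=\int a(\omega,L)\,{\bf 1}_{P_{\omega,L}(t)}(r,w)\,d\omega ,
$$
where $P_{\omega,L}(t)$ is a time periodic patch whose boundary consists of stars with radial frequency $\omega$. The system reduces to a fixed point equation for $m$. At $f_0$, and on functions $u(r)\cos(\sigma t)$, its formal linearization is $\Id-K_\sigma$. Here $K_\sigma$ is Mathur's operator on $L^2(dr/r^2)$,
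\begin{equation}\label{K0}
K_\sigma=16\pi\iint\Phi'(E_0-E)\sum_{k\ge1}\frac{\omega}{k^2\omega^2-\sigma^2}\;e_k\otimes e_k\,dE\,dL ,
\end{equation}
where $\omega=2\pi/T(E,L)$ is the radial frequency and $e_k(r)=\sin(k\theta(r))$, with $\theta$ the angle variable of the orbit. Let $\omega_*>0$ be the infimum of $\omega$ on the support of $f_0$. For $0\le\sigma<\omega_*$ the kernel of $K_\sigma$ is nonnegative. We denote its largest eigenvalue by $\lambda_0(\sigma)$ and set
$$
\Omega_*:=\sup\big\{\sigma\in[0,\omega_*):\ \lambda_0(\sigma)<1\big\}\in(0,\omega_*].
$$
By \cite{HRS,Kun}, this is the frequency of the fundamental linear mode when $\Omega_*<\omega_*$. Otherwise it is the edge of the continuous spectrum.

A pulsation is not stationary in any moving frame, and this creates difficulties that are absent from \cite{GHM}. First, the resonances $k\omega=n\Omega$ between the stars and a pulsation of frequency $\Omega$ are dense. We therefore take $a(\cdot,L)$ supported in a Diophantine set of almost full measure, so that the boundaries of the patches are KAM tori. The idea of concentrating a gradient on such tori goes back to Grad \cite{Gr} and Bruno and Laurence \cite{BL} in magnetohydrostatics. The small divisors cost $\frac98$ derivatives, whereas the Poisson equation and velocity averaging give back $\frac54$, so the linearized operator remains Fredholm. Second, the higher harmonics $n\Omega$ are not controlled by any monotonicity in $n$. We remove their possible kernels by adding a halo of arbitrarily small mass. Third, KAM theory needs a twist condition, which was not known for these models.

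We make the following assumptions, denoted by {\bf(H)}. Set $G(y):=\int_{\R^3}\Phi(y-\frac12|v|^2)\,dv$ and fix $p\in[1,2]$.
\begin{itemize}
\item[{\bf(H1)}] $\Phi$ is continuous, vanishes on $(-\infty,0]$, is smooth with $\Phi'>0$ on $(0,\infty)$, and $\Phi'\in L^p(0,1)$. The function $f_0=\Phi(E_0-E)$ is a nonzero, spherically symmetric, compactly supported stationary solution.
\item[{\bf(H2)}] $GG''\le G'^2$ on $(0,\infty)$. Moreover, there is $y_1\in(0,\infty]$ such that $yG''\le4G'$ for $0<y<y_1$, and $GG''\ge\frac45G'^2$ for $y\ge y_1$.
\end{itemize}
They hold with $p=2$ for all King models and for the polytropes with $\frac12<\kappa<\frac72$. They hold with $p=1$ for all $0<\kappa<\frac72$. Here is a short form of the main result; the full statement is Theorem \ref{main}.

\begin{theo}\label{intro}
Assume {\bf(H)} and let $\delta>0$. Then \eqref{VP} has a time periodic solution $f\ge0$ which is spherically symmetric, Lipschitz and compactly supported in $(x,v)$. Its density $\rho$ is $C^\infty$ and has minimal period $2\pi/\Omega$, and
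$$
|\Omega-\Omega_*|<\delta,\qquad \sup_{t\in\R}\|f(t)-f_0\|_{W^{1,p}(\R^6)}<\delta .
$$
\end{theo}

In particular, nonlinear Landau damping fails in every $H^1$ neighborhood of every King model. No spectral assumption is made on $f_0$. As in \cite{LZ}, the periodic solutions bifurcate from a slightly modified equilibrium. We do not claim that a branch issues from $f_0$ itself, nor that $f$ is $C^1$, nor that its support is close to that of $f_0$.

The twist condition is of independent interest. It was observed numerically in \cite{St}, where it is listed as unproved. Monotonicity along the radial orbits and along the circular orbits is due to Kunze \cite{Kun}.

\begin{theo}\label{twist}
Assume {\bf(H)}. Then $\partial_ET>0$ for every non circular orbit of $U_0$ with $E\le E_0$ and $L>0$.
\end{theo}

Section \ref{S2} sets up the patch equations and the function spaces. The linearized operator is computed in Section \ref{S3}, and its spectrum is studied in Section \ref{S4}. Section \ref{S5} constructs the invariant tori and proves the regularity of the nonlinear functional. The main theorem is proved in Section \ref{S6}. Two appendices deal with the period function and with the Nash--Moser theorem.

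\section{Phase space patch equations}\label{S2}

We write $z=(r,w)$ and $X_m(t,z,L)=\big(w,\,Lr^{-3}-m(t,r)r^{-2}\big)$. Potentials will be used up to an additive constant.

\subsection{Stationary solutions}
Let $U$ be a radial potential, $m=r^2U'$ and $H(z,L)=\frac12w^2+U(r)+\frac L{2r^2}$. We call $(E,L)$ an \emph{orbit} if $L>0$ and $\{H(\cdot,L)=E\}$ is a closed curve. Its turning points are $r_-<r_+$, its period is $T$, and $\omega=2\pi/T$. The angle $\theta$ is $\omega$ times the time elapsed since the pericenter $r_-$. An orbit is \emph{regular} if
\begin{equation}\label{reg}
\partial_ET>0\qquad\text{and}\qquad\partial_LT+\frac{\partial_ET}{2r_+^2}>0 .
\end{equation}
For $g\ge0$ put $F_g(E,L)=\int_E^\infty g(E',L)\,dE'$. Thus $f_0$ corresponds to $g_0=\Phi'(E_0-E)$. Our first task is to move the support of $g$ away from the circular and the radial orbits.

\begin{pro}\label{approx}
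Assume {\bf(H)}. There are smooth compactly supported stationary solutions $f_j=F_{g_j}(\frac12|v|^2+U_j,L)$, $j\ge1$, with the following properties.
\begin{enumerate}
\item $g_j\in C_c^\infty(\R\times(0,\infty))$ and $0\le g_j\le g_0$. The set $\{g_j>0\}$ is connected, $g_j$ vanishes to infinite order at each of its zeros, and $\supp g_j$ consists of regular orbits of $U_j$.
\item $f_j\le\max f_0$ and $f_j\to f_0$ in $W^{1,p}$. Moreover $U_j(0)=U_0(0)$, $U_j\to U_0$ in $C^1_{\rm loc}(\R^3)$, and $g_j\to g_0$ at every orbit of $U_0$ with $E<E_0$.
\item The minimum of the frequency on $\supp g_j$ tends to $\omega_*$.
\end{enumerate}
\end{pro}

\begin{proof}
Fix $\bar R$ with $U_0(\bar R)>E_0$. For $0\le g\le g_0$ we solve the radial Cauchy problem
$$
\Delta U=4\pi\Gamma_g(r,U),\qquad U(0)=U_0(0),\qquad \Gamma_g(r,U):=\int F_g\big(\tfrac12|v|^2+U,L\big)dv .
$$
This is a Volterra equation. Its solution is nondecreasing, and $\Gamma_g$ is Lipschitz in $U\ge U_0(0)$ uniformly in $g$. By Gronwall's lemma, bounded pointwise convergence of $\Gamma_g$ implies convergence of $U$ in $C^1_{\rm loc}$. In particular the densities below are supported in $r<\bar R$. We make three successive approximations, using the condition {\bf(S)} of Appendix \ref{AppA}. It holds for $U_0$ by Proposition \ref{HS}.

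\medskip\noindent$\bullet$ {\bf Step 1: extreme energies.}
Let $g_a$ be $g_0$ times a cutoff in $E$, which is positive on an interval compactly contained in $(U_0(0),E_0)$ and zero elsewhere. Let the cutoff increase to one. We have $\Gamma_{g_a}(U)=c\int g_a(E)(E-U)_+^{3/2}dE$. Hence $\Gamma_{g_a}\to\Gamma_{g_0}$ in $C^1([U_0(0),\infty))$, and in $C^2$ on compact subsets of $[U_0(0),E_0)$. So $\rho_a\to\rho_0$ in $C^1(\R^3)$, and in $C^2$ on compact subsets of $\{\rho_0>0\}$. By Lemma \ref{LemS}, {\bf(S)} eventually holds for $U_a$.

The gradients $\nabla f_a$ converge almost everywhere. They are dominated by $C\Phi'(E_0-\frac12|v|^2-U_a)$, which converges almost everywhere and whose $L^p$ norm converges. Thus $f_a\to f_0$ in $W^{1,p}$.

\medskip\noindent$\bullet$ {\bf Step 2: circular orbits.}
Fix $g_a$ and let $E_{\min}(L)=\min_r\big(U_a+\frac L{2r^2}\big)$. This function is smooth and increasing for $L>0$, and it tends to $U_0(0)$ as $L\to0$. Let $\zeta:\R\to[0,1]$ be smooth, with $\zeta=0$ exactly on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. Set
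$$
g_b=g_a\,\zeta\big((E-E_{\min}(L))/\eps\big),\qquad F_{g_a}-F_{g_b}=:h\big(E-E_{\min}(L),L\big).
$$
For small $\eps$, the function $h(e,L)$ vanishes if $e\ge2\eps$, or if $L$ lies outside a fixed compact subset of $(0,\infty)$. For $e\ge-\eps$ it satisfies $|\partial_e^i\partial_L^lh|\le C_{i,l}\,\eps^{1-i}$.

Put $e_a(x,v)=\frac12|v|^2+U_a-E_{\min}(L)$. Since $e_a\ge\frac12w^2$, the relevant velocities with $e_a\le3\eps$ form a set of measure $O(\eps^{1/2})$, uniformly in $x$. Hence $|\Gamma_{g_b}-\Gamma_{g_a}|\le C\eps^{3/2}$ as long as $|U-U_a|\le\eps$. Gronwall's lemma gives $\|U_b-U_a\|_{C^2(\{r\le\bar R\})}\le C\eps^{3/2}$.

As $e_a$ is smooth and nonnegative on $\{L>0\}$, we have $|\nabla e_a|^2\le Ce_a$ on compact subsets. So $e_b:=e_a+U_b-U_a$ satisfies $|\nabla e_b|^2\le C\eps$ on the support of $h(e_b,L)$. Therefore the derivatives of $h(e_b,L)$ of order at most two are bounded, and they are supported in $\{e_a\le3\eps\}$. It follows that $\rho_b\to\rho_a$ in $C^2(\R^3)$ and $f_b\to f_a$ in $W^{1,p}$ as $\eps\to0$. For small $\eps$, {\bf(S)} holds for $U_b$. Since $U_b-U_a=o(\eps)$, the support of $g_b$ lies strictly above the circular orbits of $U_b$.

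\medskip\noindent$\bullet$ {\bf Step 3: radial orbits.}
Fix $g_b$ and set $g_c=g_b\,\zeta_\eps(L)$, where $\zeta_\eps(L)=\zeta(3-\ln L/\ln\eps)$ and $\eps\to0$. Then $U_c\to U_b$ in $C^1_{\rm loc}$, and $\rho_c\to\rho_b$ boundedly and locally uniformly in $r>0$. We have $|\nabla L|^2\le CL$ on bounded sets, and $\int|\zeta_\eps'|^2L\,dL\le C/|\ln\eps|$. Hence $f_c\to f_b$ in $H^1$.

It remains to check \eqref{reg}. Let $s=r^2$ and $Y=sU$. By Appendix \ref{AppA}, $T/2$ is the first positive zero of $\dot s$ for
$$
\ddot s=4(E-Y'(s)),\qquad s(0)=r_+^2,\qquad\dot s(0)=0 .
$$
For $U_b$ this zero is uniformly simple on the compact set $\supp g_b\subset\{L\ge0\}$. Now $Y_c'\to Y_b'$ uniformly, and $Y_c''\to Y_b''$ boundedly and locally uniformly in $s>0$. The time spent in $\{s\le\eta\}$ during a period is $O(\sqrt\eta)$. So the coefficient $Y''(s(t))$ of the variational equation converges in $L^1(dt)$, uniformly with respect to the orbit. Consequently $T$, $\partial_ET$ and $\partial_LT$ converge uniformly on $\supp g_b\cap\{L>0\}$. By Lemma \ref{LemS}, \eqref{reg} holds for $U_b$ on all of $\supp g_b$, including $L=0$. Hence it holds for $U_c$ on $\supp g_c$.

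A diagonal choice of $g_c$ gives (1) and (2). In (3), the lower bound follows from Lemma \ref{LemS}-(2) and Step 3. The upper bound follows from the convergence of each fixed orbit.
\end{proof}

\subsection{Reformulation for periodic patches}
Let $m_*$ be a smooth stationary mass function. A \emph{sheet} for $m_*$ is a compact rectangle $J\times\Lambda\subset(0,\infty)^2$, together with a smooth function $E(\omega,L)$ such that $(E(\omega,L),L)$ is a regular orbit of frequency $\omega$. Every regular orbit lies in the interior of a sheet, and sheets persist under small smooth changes of $m_*$. We parametrize the orbits of a sheet by their angle, and write $Z=(R,W)(\theta,\omega,L)$.

\begin{lem}\label{embed}
On a sheet, the maps $(\theta,\omega)\mapsto Z$ for fixed $L$, and $(\theta,L)\mapsto Z$ for fixed $\omega$, are embeddings. The curves shrink as $\omega$ increases.
\end{lem}

\begin{proof}
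The claims about $\omega$ follow from $\partial_\omega E<0$. At any zero of $L\mapsto H(z,L)-E(\omega,L)$, its derivative is $\frac1{2r^2}+\frac{\partial_LT}{\partial_ET}$. This is positive by \eqref{reg}, because $r\le r_+$. So the zero is unique and $\det(Z_\theta,Z_L)\ne0$.
\end{proof}

Let $Q$ be a finite disjoint union of sheets, which are allowed to share orbits. Integrals in $\omega$ will include the sum over the sheets. A \emph{weight} is a finite sum $a$ of products $\chi(\omega)b(\omega,L)$, where $\chi\in L^1$ and $b$ is smooth with compact support in the interior of $Q$.

Let now $m(t,r)$ be close to $m_*$, even in $t$, and of period $2\pi/\Omega$. We look for $Z=(R,W)(t,\theta,\omega,L)$, periodic in $t$ and $\theta$, such that
\begin{equation}\label{torus}
DZ=X_m(t,Z,L),\qquad D:=\partial_t+\omega\partial_\theta .
\end{equation}
The region $P_{\omega,L}(t)$ enclosed by the curve $\theta\mapsto Z$ is then transported by the flow of $X_m$. Hence
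\begin{equation}\label{fma}
f_{m,a}(t,z,L):=\int a(\omega,L)\,{\bf 1}_{P_{\omega,L}(t)}(z)\,d\omega
\end{equation}
is constant along the characteristics. Its mass function is
$$
\cN(m)[a](t,r):=4\pi^2\iint_Qa(\omega,L)\,\big|P_{\omega,L}(t)\cap\{r'<r\}\big|\,d\omega\,dL .
$$
Thus $f_{m,a}$ solves \eqref{VPr} as soon as
\begin{equation}\label{fixed}
m=\cN(m)[a].
\end{equation}
Each solution of Proposition \ref{approx} has this form. Indeed, split $g_j$ by a partition of unity into pieces $g^i$, each supported inside a sheet and vanishing to infinite order at its zeros. On the $i$-th sheet take
\begin{equation}\label{ag}
a(\omega,L)=g^i\big(E(\omega,L),L\big)\,|\partial_\omega E(\omega,L)| .
\end{equation}

\subsection{Function spaces}
Let $I\subset(0,\infty)$ be a compact interval whose interior contains the radial ranges of all the orbits of $Q$. It is enough to solve \eqref{fixed} for $r\in I$. Indeed, $\cN(m)[a]$ vanishes near the left end of $I$, and by conservation of area it is constant in $(t,r)$ near the right end. We work in two settings.
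\begin{itemize}
\item In the \emph{periodic setting}, $m$ lies in the space $\mathcal X$ of smooth functions on $(\R/\frac{2\pi}\Omega\mathbb Z)\times I$ that are even in $t$. The weights vanish unless $\omega$ belongs to
$$
\cC=\cC_\gamma(\Omega):=\big\{\omega>0:\ |k\omega-n\Omega|\ge\gamma\Omega k^{-9/8}\ \text{ for all }k\ge1,\ n\in\mathbb Z\big\}.
$$
\item In the \emph{stationary setting}, nothing depends on $t$. We take $\mathcal X=C^\infty(I)$ and $\cC=(0,\infty)$.
\end{itemize}
Note that $\cC_\gamma(\Omega)=\Omega\,\cC_\gamma(1)$, and that the complement of $\cC_\gamma(1)$ in a bounded interval has measure $O(\gamma)$. We write $\|\cdot\|_\ell$ for the $H^\ell$ norm, $\bar m$ for the time average, and $\langle\cdot\rangle$ for the average in $(t,\theta)$. In both settings, for $\omega\in\cC\cap J$ and $\varphi(t,\theta,L)$ with $\langle\varphi\rangle=0$, the mean free solution of $D\psi=\varphi$ satisfies
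\begin{equation}\label{small}
\|D^{-1}\varphi\|_\ell\le C\|\varphi\|_{\ell+9/8}.
\end{equation}
Tame spaces and smooth tame maps are meant in the sense of Hamilton \cite{Ha}.

\begin{pro}\label{KAM}
In both settings there is a smooth tame map $m\mapsto Z(m)$, defined near $m_*$ in $\mathcal X$, which solves \eqref{torus} on each sheet for all $\omega\in\cC\cap J$. It takes values in the smooth functions of $(t,\theta,L)$ with values in ${\rm Lip}(\cC\cap J)$, with $R$ even and $W$ odd in $(t,\theta)$. If $m$ is stationary, $Z(m)$ is the parametrization of the orbits of $m$ by their angle. Finally, $(m,\chi)\mapsto\cN(m)[\chi b]\in\mathcal X$ is smooth tame for each fixed $b$, with $\chi\in L^1(\cC)$.
\end{pro}

The proof is given in Section \ref{S5}. It uses only Lemma \ref{embed} and the identities \eqref{frame} and \eqref{S0} below.

\section{Linearized operator}\label{S3}

\subsection{First representation}
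We use the moving frame of \cite{LGJV}. For any $Z$ close to the stationary parametrization, set
$$
\cE=DZ-X_m(t,Z,L),\qquad A=\partial_zX_m(t,Z,L),
$$
$$
N=\frac{(-W_\theta,R_\theta)}{|Z_\theta|^2},\qquad S=-\frac{Z_\theta\cdot(D-A)N}{|Z_\theta|^2}.
$$
We have $(D-A)Z_\theta=\cE_\theta$, $\det(Z_\theta,N)=1$ and ${\rm tr}\,A=0$. Hence $\det(Z_\theta,(D-A)N)=-\det(\cE_\theta,N)$, and for scalar functions $\xi,\nu$ we obtain
\begin{equation}\label{frame}
(D-A)(\xi Z_\theta+\nu N)=(D\xi-S\nu)Z_\theta+(D\nu)N+\xi\,\cE_\theta-\nu\det(\cE_\theta,N)N .
\end{equation}
For the stationary parametrization, $\cE=0$ and $(D-A)\partial_\omega Z=-Z_\theta$. Writing $\partial_\omega Z=\xi Z_\theta+\nu N$, we find that $\nu$ is independent of $\theta$ and $\nu\langle S\rangle=1$. Therefore, at this parametrization and near it,
\begin{equation}\label{S0}
\langle S\rangle\ne0 .
\end{equation}

For $c(t,\theta,L)$ with compact support in the interior of $\Lambda$, define $\pi_*c(t,r)$ by
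$$
\int\varphi(r)\,\pi_*c\,dr=\iint\varphi(R)\,c\,d\theta\,dL\qquad\text{for all test functions }\varphi .
$$

\begin{pro}\label{lin1}
Let $h\in\mathcal X$ and write $\partial_mZ(m)h=\xi Z_\theta+\nu N$. Then
\begin{equation}\label{nu}
D\nu=-\frac{R_\theta\,h(t,R)}{R^2},\qquad \langle S\nu\rangle=\Big\langle\frac{W_\theta\,h(t,R)}{R^2|Z_\theta|^2}\Big\rangle .
\end{equation}
The function $\mathcal Kh:=\partial_m\cN(m)[a]\,h$ satisfies
\begin{equation}\label{dK}
\partial_r\mathcal Kh=4\pi^2\int\pi_*(a\nu)\,d\omega,\qquad\partial_t\mathcal Kh=-4\pi^2\int\pi_*(aW\nu)\,d\omega .
\end{equation}
Moreover, there are $d$ and a neighborhood of $m_*$ on which, for all $\ell\in\frac{13}4+\{0,1,2,\dots\}$,
\begin{equation}\label{gain}
\|\mathcal Kh\|_\ell\le C_\ell\Big(\|h\|_{\ell-\frac18}+\big(1+\|m\|_{\ell+d}\big)\|h\|_2\Big).
\end{equation}
For $a=\chi b$, the constant is proportional to $\|\chi\|_{L^1}$.
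\end{pro}

\begin{proof}
Differentiating \eqref{torus} gives $(D-A)(\xi Z_\theta+\nu N)=(0,-h(t,R)/R^2)$. By \eqref{frame}, the component along $N$ is the first identity in \eqref{nu}. The average of the component along $Z_\theta$ is the second one.

The curves run clockwise, so the variation of $\iint_P\psi(z)\,dz$ is $\int\psi(Z)\nu\,d\theta$. The choice $\psi=\varphi(r)$ gives the first formula in \eqref{dK}. The choice $\psi=w\varphi(r)$ gives the second one, because $\partial_t\cN(m)[a]=-4\pi^2\iint wf_{m,a}\,dw\,dL$.

We turn to \eqref{gain}. All the bounds below are uniform in $\omega\in\cC\cap J$. By Lemma \ref{embed}, $(t,\theta,L)\mapsto(t,Z)$ is an embedding for $m$ near $m_*$. Regard $\tilde c=c/|\det(Z_\theta,Z_L)|$ as a function of $(t,r,w)$, extended by zero. Then $\pi_*c=\int\tilde c\,dw$. By \eqref{torus}, in these variables $D$ becomes $\partial_t+w\partial_r+F\partial_w$, with $F$ bounded in $C^1$. Thus
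$$
(\partial_t+w\partial_r)\tilde c=\varphi_0+\partial_w\varphi_1,\qquad\|\tilde c\|_0+\|\varphi_0\|_0+\|\varphi_1\|_0\le C\big(\|c\|_0+\|Dc\|_0\big).
$$
The averaging lemma of DiPerna and Lions \cite[Theorem 3]{DL} states that, for such an equation with bounded velocity support, the $H^{1/4}_{t,r}$ norm of $\int\tilde c\,dw$ is bounded by these three $L^2$ norms. We apply it after a cutoff in time and get
$$
\|\pi_*c\|_{1/4}\le C\big(\|c\|_0+\|Dc\|_0\big).
$$
Let $V=\nabla R/|\nabla R|^2$, where the gradient is taken in $(\theta,L)$ and does not vanish by Lemma \ref{embed}. Integration by parts shows that
\begin{equation}\label{push}
\partial_r\pi_*c=\pi_*\big({\rm div}(cV)\big),\qquad\partial_t\pi_*c=\pi_*\big(\partial_tc-{\rm div}(cR_tV)\big).
\end{equation}
So a derivative of order $j$ of $\pi_*c$ equals $\pi_*(\mathcal Pc)$, where $\mathcal P$ is a differential operator of order $j$. Its coefficients of order $i$ involve at most $j-i$ derivatives of $V$ and $R_t$ in total. The commutator $[D,\mathcal P]$ has order at most $j$, and its coefficients involve one more derivative. Using the tameness of $Z$ and interpolation, we obtain for every integer $j$
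$$
\|\pi_*c\|_{j+\frac14}\le C_j\Big(\|c\|_j+\|Dc\|_j+(1+\|m\|_{j+d})\big(\|c\|_0+\|Dc\|_0\big)\Big).
$$
We apply this to $c=a\nu$ and $c=aW\nu$. The first identity in \eqref{nu} and \eqref{small} control $\nu-\langle\nu\rangle$. The second identity and \eqref{S0} then control $\langle\nu\rangle$. The function $h(t,R)$ is the composition of $h$, seen as a function of $(t,r,w)$, with the embedding above. So the usual tame product and composition estimates give
$$
\|\nu\|_0+\|D\nu\|_0\le C\|h\|_2,\qquad
\|\nu\|_j+\|D\nu\|_j\le C_j\big(\|h\|_{j+\frac98}+(1+\|m\|_{j+d})\|h\|_2\big),
$$
after increasing $d$ by a fixed amount. Since $\mathcal Kh$ vanishes near the left end of $I$, \eqref{dK} yields \eqref{gain} with $\ell=j+\frac54$, $j\ge2$.
\end{proof}

\subsection{Second representation at a stationary state}
Let $\cH=L^2((0,\infty),dr/r^2)$, with scalar product $(\cdot,\cdot)$, and write $(e\otimes e)u=(u,e)e$. For an orbit, let $\theta(r)\in[0,\pi]$ be the angle at which it reaches the radius $r$. Set $e_k(r)=\sin(k\theta(r))$ on $[r_-,r_+]$, and $e_k=0$ elsewhere. For a stationary $m$ and a weight $a$, define
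\begin{equation}\label{K}
K_\sigma=16\pi\iint_Qa\sum_{k\ge1}\frac{\omega}{k^2\omega^2-\sigma^2}\;e_k\otimes e_k\,d\omega\,dL .
\end{equation}
Assume that $|k\omega-\sigma|$ is bounded below for $k\ge1$ and $(\omega,L)\in\supp a$. This holds for $\sigma=n\Omega$ in the periodic setting, for each fixed $n$. Since $\|e_k\|_\cH^2\le1/r_-$, the series converges in norm. So $K_\sigma$ is compact and self--adjoint, and its range consists of continuous functions. By dominated convergence, $K_\sigma$ is norm continuous in $\sigma$, in $m$ and in $a\in L^1(Q)$, as long as the lower bound is uniform.

\begin{pro}\label{lin2}
In the periodic setting, let $m$ be stationary and $n\ge1$. Then
$$
\partial_m\cN(m)[a]\big(u(r)\cos(n\Omega t)\big)=(K_{n\Omega}u)(r)\cos(n\Omega t),\qquad u\in C^\infty(I).
$$
On time independent functions, $\partial_m\cN(m)[a]$ is the derivative computed in the stationary setting. Every element of the kernel of $\Id-K_{n\Omega}$ in $\cH$ is smooth.
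\end{pro}

\begin{proof}
Let $\sigma=n\Omega$. The odd function $R_\theta u(R)/R^2$ equals $\sum_{k\ge1}u_k\sin(k\theta)$, with $u_k=\frac2\pi(u,e_k)$. By \eqref{nu} we have $\langle\nu\rangle=0$ and
$$
\nu=\sum_{k\ge1}\frac{u_k}2\Big(\frac{\cos(k\theta+\sigma t)}{k\omega+\sigma}+\frac{\cos(k\theta-\sigma t)}{k\omega-\sigma}\Big).
$$
Therefore
$$
\int{\bf 1}_{\{R<r\}}\,\nu\,d\theta=2\cos(\sigma t)\sum_{k\ge1}\frac{\omega\,u_k\,e_k(r)}{k^2\omega^2-\sigma^2},
$$
and the formula follows from \eqref{dK}. The second claim follows from Proposition \ref{KAM}. By \eqref{gain}, $K_{n\Omega}$ is compact on $H^\ell(I)$ for arbitrarily large $\ell$, and it is compact on $L^2(I)$. The index argument in the proof of Lemma \ref{Fred} then gives the last claim.
\end{proof}

\section{Spectral study}\label{S4}

We now construct a stationary solution close to $f_0$, with a Diophantine weight, at which the linearized operator has a one--dimensional kernel and a transversality condition holds.

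\subsection{Eigenvalue problem}

\begin{pro}\label{PF}
Let $m$ be stationary, and let $a\ge0$ be a nonzero weight supported in $\{\omega\ge\omega_0\}$. For $0\le\sigma<\omega_0$, let $\lambda(\sigma)$ be the largest eigenvalue of $K_\sigma$.
\begin{enumerate}
\item The kernel of $K_\sigma$ is nonnegative. The function $\lambda(\sigma)=\|K_\sigma\|$ is positive, continuous and strictly increasing.
\item Let $O$ be the union of the intervals $(r_-,r_+)$ over the support of the measure $a\,d\omega\,dL$. If $O$ is connected, then $\lambda(\sigma)$ is simple.
\end{enumerate}
\end{pro}

\begin{proof}
{\bf(1)} The Dirichlet Green function of $-\partial_\tau^2-\sigma^2$ on $(0,T/2)$ is, for $\tau\le\tau'$,
$$
\mathcal G(\tau,\tau')=\frac{2\omega}\pi\sum_{k\ge1}\frac{\sin(k\omega\tau)\sin(k\omega\tau')}{k^2\omega^2-\sigma^2}
=\frac{\sin(\sigma\tau)\sin(\sigma(T/2-\tau'))}{\sigma\sin(\sigma T/2)},
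$$
with the obvious limit at $\sigma=0$. It is positive because $\sigma T/2<\pi$. With $\tau(r)=\theta(r)/\omega$, the kernel of $K_\sigma$ with respect to $dr'/r'^2$ is
\begin{equation}\label{kernel}
8\pi^2\iint_{\{r,r'\in(r_-,r_+)\}}a\;\mathcal G\big(\tau(r),\tau(r')\big)\,d\omega\,dL\ \ge0 .
\end{equation}
Each coefficient in \eqref{K} is positive and strictly increasing in $\sigma$. This gives the other claims.

{\bf(2)} Let $u$ be an eigenfunction for $\lambda(\sigma)$. It is continuous and vanishes outside $O$. By \eqref{kernel}, $|u|$ also maximizes the Rayleigh quotient, so it is an eigenfunction as well. The kernel is positive whenever $r$ and $r'$ lie in one of the intervals that form $O$. Hence the zero set of $|u|$ is both open and closed in $O$, and it must be empty. If there were two independent eigenfunctions, a nonzero combination of them would vanish at a point of $O$.
\end{proof}

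With $g_0\,dE$ in place of $a\,d\omega$, part (1) also applies to the operator \eqref{K0}. Indeed, $L\le Cr_-^2$ on the support of $f_0$, so $\|e_k\|_\cH^2\le CL^{-1/2}$, which is integrable.

\begin{pro}\label{limit}
We have $\lambda_0(0)\le\frac34$, and hence $\Omega_*>0$. If $\lambda_j$ is the largest eigenvalue associated with the solution $f_j$ of Proposition \ref{approx}, then $\lambda_j(\sigma)\to\lambda_0(\sigma)$ for every $\sigma\in[0,\omega_*)$.
\end{pro}

\begin{proof}
We use the function $rw$, as in the classical proof of Antonov's inequality, see \cite{GR}. Let $\varphi=m_0+4\pi r^3\rho_0$. Along an orbit, $rw$ vanishes at the turning points and satisfies $-\partial_\tau^2(rw)=\varphi w/r^2$. Since $dr=w\,d\tau$, \eqref{kernel} gives
$$
K_0\varphi=8\pi^2\iint g_0\,rw\,dE\,dL=4\pi r^3\rho_0\le\tfrac34\varphi .
$$
The last inequality holds because $\rho_0$ is nonincreasing. Schur's test proves the first claim.

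For the second one, write \eqref{K} for $f_j$ in the variables $(E,L)$. By Proposition \ref{approx}, each term of the integrand converges in norm almost everywhere. It is dominated by $Cg_0L^{-1/2}k^{-2}$ on a bounded set. So the operators converge in norm.
\end{proof}

\subsection{Fredholm structure of the zero mode}
Fix one of the solutions of Proposition \ref{approx}. Rename its data as $g$, $U_1$, $m_1$, and let $a_1$ be its weight \eqref{ag}. With a fixed weight, the stationary problem might be degenerate. We avoid this by a finite rank correction of the weight.

\begin{pro}\label{zero}
There is a finite rank operator $\Theta:L^2(I)\to C_c^\infty(\{a_1>0\})$ with the following property. Set
$$
a_\chi(m):=\chi(\omega)\big(a_1+\Theta(\bar m-m_1)\big).
$$
For $\chi$ close to $1$ in $L^1$, the equation $m-\cN(m)[a_\chi(m)]=0$ has a stationary solution $m_\chi\in C^\infty(I)$. It depends continuously on $\chi$ and equals $m_1$ for $\chi=1$. The derivative of the equation at $m_\chi$ is invertible on $C^\infty(I)$. Moreover $|\Theta(m_\chi-m_1)|\le\frac12a_1$.
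\end{pro}

\begin{proof}
We work in the stationary setting and put $\mathcal K=\partial_m\cN(m_1)[a_1]$. Given $h\in C^\infty(I)$, let $V_h$ be the primitive of $h/r^2$ that vanishes at $\min I$. Let $a^\eps$ be the weight \eqref{ag} defined by the same functions $g^i$ and by the potential $U_1+\eps V_h$. Then
$$
\cN(m_1+\eps h)[a^\eps](r)=\int_{\min I}^r4\pi r'^2\,\Gamma_g(r',U_1+\eps V_h)\,dr' .
$$
Differentiating at $\eps=0$, with $\dot a=\partial_\eps a^\eps|_{\eps=0}$, we get
$$
\mathcal Kh+\cN(m_1)[\dot a]=\mathcal Vh:=\int_{\min I}^r4\pi r'^2\,\partial_U\Gamma_g(r',U_1)\,V_h\,dr' .
$$
The operator $\mathcal V$ is of Volterra type, so $\Id-\mathcal V$ maps $C^\infty(I)$ onto itself. The function $\dot a$ vanishes to infinite order on $\{a_1=0\}$, so it is a $C^\infty$ limit of elements of $C_c^\infty(\{a_1>0\})$. Therefore
$$
{\rm Range}(\Id-\mathcal K)+\cN(m_1)\big[C_c^\infty(\{a_1>0\})\big]
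$$
is dense in $H^{13/4}(I)$. By \eqref{gain}, $\Id-\mathcal K$ is Fredholm of index zero, so this sum is the whole space.

Let $(\varphi_i)$ be an $L^2$ orthonormal basis of the kernel. Choose the same number of functions $b_i\in C_c^\infty(\{a_1>0\})$ such that the $\cN(m_1)[b_i]$ span a complement of the range. Set $\Theta h=\sum_ib_i\int_Ih\varphi_i\,dr$. Then $h\mapsto h-\mathcal Kh-\cN(m_1)[\Theta h]$ is injective. We conclude by Lemma \ref{Fred}, with the parameter $\chi$.
\end{proof}

\subsection{Choice of the frequency}

\begin{pro}\label{tune}
Let $\delta>0$. One can choose the solution $m_1$ above, numbers $\Omega,\gamma>0$, and the indicator function $\chi$ of a subset of $\cC_\gamma(\Omega)$, such that the following holds for $m_*=m_\chi$ and $a=a_\chi(m_*)$.
\begin{enumerate}
\item $|\Omega-\Omega_*|<\delta$, $\ \|f_{m_*,a}-f_0\|_{W^{1,p}}<\delta$, and $\max f_{m_*,a}<\max f_0+\delta$.
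\item The largest eigenvalue of $K_\Omega$ is equal to $1$ and is simple.
\end{enumerate}
\end{pro}

\begin{proof}
We take $m_1$ far along the sequence of Proposition \ref{approx}. Then we consider only indicator functions $\chi$ in a small $L^1$ neighborhood $\mathcal U$ of $1$. The two bounds on $f_{m_*,a}$ then follow from Proposition \ref{Lip}.

If $\mathcal U$ is small, the set $O$ of Proposition \ref{PF} is connected. To see this, let $c>0$ be a lower bound for $r_+-r_-$ on $\supp g$. Cover this connected compact set by finitely many open balls, centered in $\{g>0\}$, on which $r_\pm$ vary by less than $c/10$. For small $\mathcal U$, the part of $Q$ corresponding to each ball has positive weight, and the turning points move by less than $c/10$. So any two orbits coming from the same ball, or from intersecting balls, have overlapping radial ranges. This proves the claim.

Write $\lambda(\chi,\sigma)$ for the largest eigenvalue, and let $\omega_0$ be the minimum of $\omega$ on $\supp a_1$. Fix $\Omega_-\in(0,\Omega_*)$ with $\Omega_->\Omega_*-\delta$. By Propositions \ref{approx} and \ref{limit}, we may assume that $\Omega_-<\omega_0$ and $\lambda(1,\Omega_-)<1$. We claim that there are $\chi_0\in\mathcal U$ and $\Omega_+\in(\Omega_-,\Omega_*+\delta)$, strictly below the frequencies in $\supp(\chi_0a_1)$, such that
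\begin{equation}\label{cross}
\lambda(\chi_0,\Omega_-)<1<\lambda(\chi_0,\Omega_+).
\end{equation}

If $\Omega_*<\omega_*$, fix $\Omega_+$ slightly above $\Omega_*$ before choosing $m_1$. Then $\lambda_0(\Omega_+)>1$, and \eqref{cross} holds with $\chi_0=1$ by Proposition \ref{limit}.

If $\Omega_*=\omega_*$, we may assume $\omega_0<\Omega_*+\delta$. Choose $(\omega',L')$ with $a_1(\omega',L')>0$, and put $\chi_0=1-{\bf 1}_{[\omega_0,\omega')}$. We take $\omega'$ so close to $\omega_0$ that $\omega'<\Omega_*+\delta$, $\chi_0\in\mathcal U$ and $\lambda(\chi_0,\Omega_-)<1$. Test \eqref{K} against ${\bf 1}_I$, and keep only the term $k=1$ and the orbits near $(\omega',L')$. For some $c,\eta>0$ we get
$$
\lambda(\chi_0,\sigma)\ge c\int_{\omega'}^{\omega'+\eta}\frac{d\omega}{\omega-\sigma}\longrightarrow\infty\qquad\text{as }\sigma\uparrow\omega' .
$$
This proves \eqref{cross}.

Now let $\chi_{\gamma,\Omega}=\chi_0{\bf 1}_{\cC_\gamma(\Omega)}$. As $\gamma\to0$, it tends to $\chi_0$ in $L^1$, uniformly in $\Omega\in[\Omega_-,\Omega_+]$. For fixed $\gamma$ it is continuous in $\Omega$, because dilations act continuously on $L^1$. Hence, for small $\gamma$, the function $\Omega\mapsto\lambda(\chi_{\gamma,\Omega},\Omega)$ is continuous, is less than $1$ at $\Omega_-$, and is greater than $1$ at $\Omega_+$. So it takes the value $1$. Simplicity follows from Proposition \ref{PF}.
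\end{proof}

\subsection{Higher harmonics and transversality}
From now on $m_*$, $\Omega$, $\gamma$ and $\chi$ are given by Proposition \ref{tune}. Set
$$
\mathcal Z_n=\ker(\Id-K_{n\Omega}),\qquad\mathscr S=\{n\ge1:\ \mathcal Z_n\ne\{0\}\}.
$$
The elements of $\mathcal Z_n$ are smooth and supported in $I$. The set $\mathscr S$ is finite, by Proposition \ref{lin2} and the compactness given by \eqref{gain}. Moreover $\mathcal Z_1=\R u_*$, with $\|u_*\|_\cH=1$. We shall act on these kernels with a few stars on very elongated orbits.

\begin{lem}\label{halo}
There are an integer $j\ge1$, a sheet $[\frac\Omega{j+2},\frac\Omega j]\times\Lambda$ for $m_*$, and a smooth function $\beta\ge0$ supported in the interior of $\Lambda$, such that
$$
\int\beta(L)\,(u,e_k)^2\,dL>0
$$
for every frequency $\omega$ of this sheet, every $k\ge1$, and every continuous $u\ne0$ supported in $I$.
\end{lem}

\begin{proof}
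Let $M$ be the total mass, and normalize the potential by $U(\infty)=0$. At zero energy the pericenter solves $L=2r^2|U(r)|$. Since $|U|\ge m_*/r$, the right hand side has positive derivative, and it increases from $0$ to $\infty$. Choose $\Lambda$ and $\beta$ so that the zero energy pericenters with $\beta(L)>0$ cover a neighborhood of $I$.

Outside a large ball the motion is Keplerian. For $L\in\Lambda$, the time spent inside that ball is smooth up to $E=0$, both for $U$ and for $-M/r$. Hence
$$
T=2\pi M(-2E)^{-3/2}+\widetilde T(E,L),
$$
with $\widetilde T$ smooth up to $E=0$. As $E\uparrow0$ we have $r_+\sim M/|E|$. So $\partial_ET/r_+^2\to\infty$, while $\partial_LT$ stays bounded. Thus \eqref{reg} holds, and for large $j$ we obtain a sheet. For each of its frequencies, the apocenters lie beyond $I$ and the pericenters with $\beta(L)>0$ cover $I$.

Fix $\omega$. By Lemma \ref{embed} we may use $y=r_-$ as a parameter instead of $L$. For $y\le r$ in $I$, $w^2$ is $r-y$ times a smooth positive function of $(y,r)$. It follows that $e_k(r)=(r-y)^{1/2}\psi(y,r)$, with $\psi$ smooth and $\psi(y,y)>0$. If the integral in the statement vanishes, then
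$$
\int_y^{\max I}(r-y)^{1/2}\psi(y,r)\,u(r)\frac{dr}{r^2}=0\qquad\text{for all }y\in I .
$$
Multiply by $(y-y')^{-1/2}$ and integrate over $y\in(y',\max I)$. We obtain
$$
\int_{y'}^{\max I}(r-y')\,\tilde\psi(y',r)\,u(r)\frac{dr}{r^2}=0,
$$
with $\tilde\psi$ smooth and $\tilde\psi(y,y)=\frac\pi2\psi(y,y)$. Two derivatives in $y'$ turn this into a homogeneous Volterra equation of the second kind. Hence $u=0$.
\end{proof}

We add this sheet to $Q$ and enlarge $I$ accordingly. The old weight and $\Theta$ involve only the restriction of $m$ to the old interval. So the spaces $\mathcal Z_n$ do not change, and the stationary derivative remains injective. Given weights $b_1,b_2$ on the new sheet and $\mu\in\R^2$, set
\begin{equation}\label{Psi}
\Psi(m,\mu)=m-\cN(m)\big[a_\chi(m)+\mu_1b_1+\mu_2b_2\big].
\end{equation}
By Lemma \ref{Fred}, the stationary zeros of $\Psi$ near $(m_*,0)$ form a smooth family $m(\mu)$.

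Assume that $b_1$ and $b_2$ vanish for $\omega\notin\cC_{\gamma'}(\Omega)$, with some $\gamma'\in(0,\gamma]$. Then $\Psi$ is also defined in the periodic setting. By Proposition \ref{lin2}, $\partial_m\Psi(m(\mu),\mu)$ preserves each time frequency. On the $n$-th one, $n\ge1$, it acts as $\Id-K_{n\Omega}(\mu)$, where $K_{n\Omega}(\mu)$ is the operator \eqref{K} for $m(\mu)$ and its weight. Define
$$
h_*=u_*(r)\cos(\Omega t),\qquad\mathfrak p(h)=\frac\Omega\pi\int_0^{2\pi/\Omega}\big(h(t),u_*\big)\cos(\Omega t)\,dt,\qquad\Pi h=\mathfrak p(h)\,h_*,
$$
and, for small $\mu$,
$$
u_\mu=\big(\Id-K_\Omega(\mu)+u_*\otimes u_*\big)^{-1}u_*,\qquad\Delta(\mu)=(u_\mu,u_*)-1 .
$$
These are smooth in $\mu$ by Lemma \ref{Fred}. We have $u_0=u_*$ and $\Delta(0)=0$. If $\Delta(\mu)=0$, then $K_\Omega(\mu)u_\mu=u_\mu$.

\begin{pro}\label{trans}
One can choose $\gamma'$ and bounded weights $b_1,b_2\ge0$ as above, such that there are points $\mu\in(0,\infty)^2$, arbitrarily close to $0$, at which
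\begin{enumerate}
\item $\partial_m\Psi(m(\mu),\mu)+\Pi$ is injective on $\mathcal X$;
\item $\Delta(\mu)=0$ and $\partial_{\mu_1}\Delta(\mu)>0$.
\end{enumerate}
\end{pro}

\begin{proof}
Consider first a weight $b=\tilde\chi(\omega)\beta(L)$, where $\tilde\chi\ge0$ is bounded, has integral one, and is supported in some $\cC_{\gamma'}(\Omega)$. Add a small multiple of $b$ to $a_\chi(m)$ and follow the stationary solution. For $n\in\mathscr S$ and $u\in\mathcal Z_n$ with $\|u\|_\cH=1$, let $q_n[b](u)$ be the derivative of $(K_{n\Omega}u,u)$ along this path at the origin. It is linear in $b$, and
\begin{equation}\label{q}
q_n[b](u)=16\pi\iint b\sum_{k\ge1}\frac{\omega\,(u,e_k)^2}{k^2\omega^2-n^2\Omega^2}\,d\omega\,dL+O(1).
\end{equation}
The remainder is bounded independently of $\tilde\chi$ and $\gamma'$. Indeed, it is the response of the old sheets, where $\gamma$ is fixed, to the variation of the stationary solution. This variation solves a fixed invertible equation with right hand side $\cN(m_*)[b]$. The latter is bounded in $C^\infty$ by Proposition \ref{KAM} in the stationary setting.

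For $n\in\mathscr S$ put $\omega_n=\Omega/(j+\frac1n)$. The equation $k\omega_n=n'\Omega$ has an integer solution $k$ if and only if $n$ divides $n'$. Every interval meets $\cC_{\gamma'}(\Omega)$ in positive measure if $\gamma'$ is small. So we may choose weights of the above form as follows:
\begin{itemize}
\item $b^+$ with frequencies in $\omega_1+(\eta_0,2\eta_0)$, and $b^-$ with frequencies in $\omega_1-(\eta_0,2\eta_0)$;
\item for $n\in\mathscr S\setminus\{1\}$, $b^{(n)}$ with frequencies in $\omega_n+(\eta,2\eta)$.
\end{itemize}
For $b^{(n)}$, all the denominators in \eqref{q} that become small with $\eta$ are positive. By Lemma \ref{halo} and the finite dimension of the $\mathcal Z_n$, there are $c,C>0$ such that, for small $\eta_0,\eta$ and all $n,n'\in\mathscr S\setminus\{1\}$,
$$
\pm q_1[b^\pm]\ge\frac c{\eta_0}-C,\qquad|q_1[b^{(n)}]|\le C,\qquad q_{n'}[b^{(n)}]\ge-C,\qquad q_n[b^{(n)}]\ge\frac c\eta-C .
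$$
Take $b_1=b^+$ and $b_2=b^-+\sum_nb^{(n)}$. By self--adjointness, $\partial_{\mu_i}\Delta(0)=q_1[b_i](u_*)$. Fix $\eta_0$ and $b^\pm$ so that $\partial_{\mu_1}\Delta(0)\ge1$ and $\partial_{\mu_2}\Delta(0)\le-1$ for all small $\eta$. Near the origin, the zero set of $\Delta$ is then a curve
$$
\mu_1=\alpha\mu_2+O(\mu_2^2),
$$
where $\alpha>0$ is bounded independently of $\eta$. Now fix $\eta$ so small that $q_n[\alpha b_1+b_2]>0$ on the unit sphere of $\mathcal Z_n$, for every $n\in\mathscr S\setminus\{1\}$.

Assertion (2) holds on this curve for small $\mu_2>0$. We check (1) on each time frequency. On the closed subspace of $H^{13/4}$ spanned by the frequencies $n\notin\mathscr S$, including $n=0$, the operator is invertible at $\mu=0$. It remains so by the norm continuity in Lemma \ref{Fred}. The same applies to $n=1$, because of $\Pi$.

Finally, let $n\in\mathscr S\setminus\{1\}$. Suppose that $K_{n\Omega}(\mu)\varphi_\mu=\varphi_\mu$ with $\|\varphi_\mu\|_\cH=1$, for a sequence of points of the curve with $\mu_2\downarrow0$. By compactness and norm continuity, a subsequence of $\varphi_\mu$ converges to a unit vector $u\in\mathcal Z_n$. Self--adjointness gives
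$$
\big((K_{n\Omega}(\mu)-K_{n\Omega}(0))u,\varphi_\mu\big)=0 .
$$
Since $u$ is smooth, $\mu\mapsto K_{n\Omega}(\mu)u$ is smooth by Propositions \ref{KAM} and \ref{lin2}. Dividing by $\mu_2$ and passing to the limit, we get $q_n[\alpha b_1+b_2](u)=0$. This is a contradiction.
\end{proof}

\section{Nonlinear action}\label{S5}

The two results of this section do not depend on Section \ref{S4}.

\subsection{Persistence of the patches}

\begin{proof}[Proof of Proposition \ref{KAM}]
We work on one sheet, with smooth functions of $(t,\theta,L)$ taking values in the Banach algebra ${\rm Lip}(\cC\cap J)$. They form a tame space, as one sees by extension in $L$ and Fourier series, exactly as for scalar functions. Products and the composition $(Z,m)\mapsto X_m(t,Z,L)$ are smooth tame. Indeed, the usual estimates hold for each $\omega$, and they hold for difference quotients in $\omega$ by the mean value formula. The operator $D^{-1}$ is tame, because the Lipschitz norm of its symbol grows polynomially in $k$.

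Parities are taken with respect to $(t,\theta)\mapsto(-t,-\theta)$. If $Z$ is (even, odd), then so is $N$. In that case $Z_\theta$ and $\cE(Z,m)$ are (odd, even), and $S$ is even. We apply Theorem \ref{Ham}-(3) to $\cE$, acting between these parity classes.

An (odd, even) function can be written as $\varphi=\varphi_1Z_\theta+\varphi_2N$, with $\varphi_1$ even and $\varphi_2$ odd. In particular $\langle\varphi_2\rangle=0$. By \eqref{S0} we may define
$$
\nu=D^{-1}\varphi_2-\frac{\langle\varphi_1+SD^{-1}\varphi_2\rangle}{\langle S\rangle},\qquad\xi=D^{-1}(\varphi_1+S\nu).
$$
Then $\xi Z_\theta+\nu N$ is (even, odd), and it is a smooth tame function of $(Z,m,\varphi)$. By \eqref{frame},
$$
\partial_Z\cE\,(\xi Z_\theta+\nu N)=\varphi+\xi\,\cE_\theta-\nu\det(\cE_\theta,N)N .
$$
The error is bilinear in $(\cE,\varphi)$. So we obtain a smooth tame solution $Z(m)$ in any prescribed neighborhood of the stationary parametrization.

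Suppose that $m$ is stationary. Then $D\,H(Z,L)=0$, so $H(Z,L)$ is independent of $(t,\theta)$, and $Z$ lies on a single orbit. Its angle on this orbit is $\theta+\vartheta$, with $\vartheta$ small, periodic and odd. The frequency of the orbit is $\omega+D\vartheta$. Averaging shows that this frequency is $\omega$, and then $\vartheta=0$. Since $\partial_ET>0$, the orbit is locally determined by $(\omega,L)$. This identifies $Z(m)$.

Finally, Green's formula gives
$$
\partial_r\cN(m)[\chi b]=4\pi^2\int\chi(\omega)\,\pi_*(bWR_\theta)\,d\omega .
$$
We have $\|\pi_*c\|_{L^1}\le\|c\|_{L^1}$. Together with \eqref{push} and the Sobolev embedding, this gives tame estimates for $(R,c)\mapsto\pi_*c$, uniformly in $\omega$. The derivative of this map in the direction $(\dot R,\dot c)$ is $\pi_*(\dot c-{\rm div}(c\dot RV))$, which has the same form. So all its derivatives are tame. Integration in $\omega$ and $r$ completes the proof.
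\end{proof}

\subsection{Regularity of the distribution function}

\begin{pro}\label{Lip}
In both settings, let $m$ be close to $m_*$, and let the factors $\chi$ in the weight $a$ be bounded. Then $f_{m,a}$ is Lipschitz in $(t,x,v)$ and compactly supported in $(x,v)$.

Suppose that $m$ converges in $\mathcal X$ to a stationary function, that the factors $\chi$ stay bounded and converge in $L^1$, and that the factors $b$ converge in $C^1$. Then $f_{m,a}(t)$ converges in $L^\infty\cap W^{1,p}(\R^6)$, uniformly in $t$.
\end{pro}

\begin{proof}
It suffices to treat one sheet. Write $Z(m)=Z(\bar m)+\widetilde Z$. The first term is defined and smooth for all $\omega\in J$. The second one is small in the Lipschitz norm with respect to all the variables. We extend it to $\omega\in J$ linearly on the gaps of $\cC\cap J$, and by constants outside the convex hull of this set. The Lipschitz norm remains small.

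By Lemma \ref{embed}, the map $\Xi:(t,\theta,\omega,L)\mapsto(t,Z,L)$ is then bi--Lipschitz onto its image, and the curves remain nested. On the image,
$$
f_{m,a}=\mathfrak f\circ\Xi^{-1},\qquad\mathfrak f(\omega,L)=\int_{\omega'<\omega}a(\omega',L)\,d\omega' .
$$
Outside the largest curve $f_{m,a}=0$, and inside the smallest one $f_{m,a}=\int a\,d\omega$. So $f_{m,a}$ is Lipschitz in $(t,r,w,L)$. It is supported where $(r,w,L)$ lies in a compact subset of $\{r>0,\ L>0\}$, and therefore it is Lipschitz in $(t,x,v)$.

Under the convergence assumptions, $\mathfrak f$ converges in $L^\infty\cap W^{1,p}$. The map $\Xi$ converges in the Lipschitz norm to a smooth stationary embedding. The conclusion follows from the chain rule, after approximating the limit of $\nabla\mathfrak f$ in $L^p$ by continuous functions with compact support.
\end{proof}

\section{Main result}\label{S6}

The following statement contains Theorem \ref{intro}.

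\begin{theo}\label{main}
Assume {\bf(H)} and let $\delta>0$. There exist $\Omega>0$ with $|\Omega-\Omega_*|<\delta$, a number $\eps_0>0$, a nonzero function $u\in C_c^\infty(0,\infty)$, and spherically symmetric solutions $f^\eps$ of \eqref{VP}, $|\eps|<\eps_0$, with the following properties.
\begin{enumerate}
\item $f^\eps$ is Lipschitz on $\R\times\R^6$, compactly supported in $(x,v)$, and $\frac{2\pi}\Omega$--periodic in time. It satisfies $0\le f^\eps\le\max f_0+\delta$, and its density is $C^\infty$.
\item The solution with $\eps=0$ is stationary. The mass function $m^\eps$ depends smoothly on $\eps$, and in every $C^\ell$ norm
$$
m^\eps(t,r)-\bar m^\eps(r)=\eps\,u(r)\cos(\Omega t)+O(\eps^2).
$$
In particular, for $\eps\ne0$ the density has minimal period $2\pi/\Omega$.
\item $\sup_t\|f^\eps(t)-f_0\|_{W^{1,p}(\R^6)}<\delta$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $\Psi$ be given by \eqref{Psi}, and let $\mu^\sharp$ be one of the points of Proposition \ref{trans}. We take it so close to $0$ that $m(\mu^\sharp)$ lies in the neighborhoods of Propositions \ref{KAM}, \ref{lin1} and \ref{Lip}. We also require that the strict bounds of Proposition \ref{tune}-(1) still hold, and that $|\Theta(m(\mu^\sharp)-m_1)|\le\frac34a_1$.

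We freeze $\mu_2=\mu_2^\sharp$ and consider, in the periodic setting, the equation
\begin{equation}\label{LS}
\Psi(m,\mu)+\Pi m=\eps h_* .
\end{equation}
Its derivative in $m$ is the identity minus an operator satisfying \eqref{gain}. This follows from Proposition \ref{lin1}, since $\Theta$ and $\Pi$ contribute only smoothing terms of finite rank. By Proposition \ref{trans}-(1) and Lemma \ref{Fred}, \eqref{LS} has a locally unique solution $m(\eps,\mu_1)$, which is smooth near $(0,\mu_1^\sharp)$.

Since $\Pi$ vanishes on stationary functions, uniqueness gives $m(0,\mu_1)=m(\mu)$. Differentiating \eqref{LS}, we find
$$
\partial_\eps m(0,\mu_1)=u_\mu(r)\cos(\Omega t).
$$
Hence the function
$$
\mathcal B(\eps,\mu_1)=\eps^{-1}\mathfrak p\big(m(\eps,\mu_1)\big)-1
$$
extends smoothly to $\eps=0$, and $\mathcal B(0,\mu_1)=\Delta(\mu)$. By Proposition \ref{trans}-(2), there is a smooth function $\mu_1(\eps)$ with $\mu_1(0)=\mu_1^\sharp$ and $\mathcal B(\eps,\mu_1(\eps))=0$.

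Set $m^\eps=m(\eps,\mu_1(\eps))$. Then $\Pi m^\eps=\eps h_*$, so \eqref{LS} reduces to \eqref{fixed} with the weight
$$
a^\eps=a_\chi(m^\eps)+\mu_1(\eps)\,b_1+\mu_2^\sharp\,b_2 .
$$
This weight is bounded, and it is nonnegative for small $\eps$. Therefore $f^\eps=f_{m^\eps,a^\eps}$ is a nonnegative solution of \eqref{VP}. Its density $\partial_rm^\eps/(4\pi r^2)$ is smooth and vanishes near the origin. Assertion (2) holds with $u=u_{\mu^\sharp}$. The rest follows from Proposition \ref{Lip}.
\end{proof}

\subsection{Special cases: polytropes and King models}
We check {\bf(H)} for these models. They have compact support, see \cite[Section 2]{HRS}. So {\bf(H1)} holds with $p=2$ for the King models, and it holds for a polytrope whenever $p(1-\kappa)<1$.

For a polytrope, $G=c\,y^{\kappa+3/2}$. Hence $GG''\le G'^2$ and $yG''/G'=\kappa+\frac12<4$. This is {\bf(H2)} with $y_1=\infty$.

For a King model,
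$$
G(y)=(2\pi)^{3/2}\sum_{i\ge1}\frac{y^{i+3/2}}{\Gamma(i+5/2)},
$$
where $\Gamma$ is Euler's function. Thus $G'/G=1+c\,y^{3/2}/G$ with $c>0$. This is decreasing, which gives $GG''\le G'^2$. Since the coefficients of the series are positive, the Cauchy--Schwarz inequality shows that $n_1=yG'/G$ and $n_2=yG''/G'$ are increasing. The function $n_2$ goes from $\frac32$ to $\infty$, and we define $y_1$ by $n_2(y_1)=4$. From $0\le yn_1'/n_1=1+n_2-n_1$ we get, for $y\ge y_1$,
$$
\frac{GG''}{G'^2}=\frac{n_2}{n_1}\ge\frac{n_2}{n_2+1}\ge\frac45 .
$$

\appendix

\section{Period function}\label{AppA}

We use H\'enon's variables \cite{He}, namely $s=r^2$ and $Y(s)=sU(\sqrt s)$. Then
$$
\dot s^2=8\big(Es-\tfrac L2-Y(s)\big),\qquad\ddot s=4(E-Y'(s)),\qquad4Y''=4\pi\rho+\frac m{r^3}.
$$
Let $s_\pm=r_\pm^2$. In terms of divided differences, $E=Y[s_-,s_+]$ and
$$
Es-\tfrac L2-Y(s)=(s-s_-)(s_+-s)\,Y[s_-,s,s_+].
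$$
Hence
\begin{equation}\label{T}
T=\frac1{\sqrt2}\int_0^\pi Y\big[s_-,\ s_-\cos^2\tfrac\phi2+s_+\sin^2\tfrac\phi2,\ s_+\big]^{-1/2}d\phi .
\end{equation}
Recall that $2Y[s_1,s_2,s_3]$ is the mean of $Y''$ over the convex combinations of $s_1,s_2,s_3$. So if $Y''$ is continuous and positive, \eqref{T} extends $T$ continuously to $0\le s_-\le s_+$. In particular $\omega_*>0$.

We shall use the following criterion of Schaaf \cite{Sc}.

\begin{theo}\label{Schaaf}
Let $V$ be $C^4$ on an open interval, with a single critical point, which is a nondegenerate minimum. Assume that $5V'''^2-3V''V''''>0$ wherever $V''>0$, and that $V'V'''<0$ wherever $V''=0$. Then the period of the closed orbits of $\ddot q=-V'(q)$ has positive derivative with respect to the energy.
\end{theo}

The first assumption says that $(V'')^{-2/3}$ has positive second derivative.

Consider a radial potential with $C^1$ density, which is smooth on $\{U<E_0\}$ and satisfies $U(0)<E_0<U(\bar R)$. Put $B_E=E-Y'+sY''$, so that $B_E'=sY'''$. We say that $U$ satisfies {\bf(S)} if the following conditions hold:
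\begin{itemize}
\item $Y'''<0<Y''$ on $[0,\bar R^2]$;
\item $B_{E_0}$ vanishes at a point $s_0$ of the region $\{U<E_0\}$;
\item on $[0,s_0]$ one has
\begin{equation}\label{Sineq}
-B_{E_0}\big(4Y'''+sY''''\big)+\tfrac53s^2Y'''^2>0 .
\end{equation}
\end{itemize}

\begin{lem}\label{LemS}
Assume that $U$ satisfies {\bf(S)}.
\begin{enumerate}
\item The inequalities \eqref{reg} hold for all orbits with $E\le E_0$. They also hold for $L=0$ and $U(0)<E\le E_0$.
\item Consider potentials as above, with the same value at the origin, whose densities converge to $\rho$ in $C^1(\{r\le\bar R\})$ and in $C^2$ on a neighborhood of $\{r^2\le s_0\}$. Then they eventually satisfy {\bf(S)}. The upper limit of their maximal periods on $\{E\le E_0\}$ is at most the maximal period of $U$ on $\{E\le E_0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf(1)} Since $Y'''<0$, \eqref{T} gives $\partial T/\partial s_\pm>0$. The vector field $\partial_L+\frac1{2s_+}\partial_E$ fixes $s_+$ and increases $s_-$ at a positive rate. This proves the second inequality in \eqref{reg}. When $L=0$, the field $\partial_E$ fixes $s_-=0$ and increases $s_+$, so $\partial_ET>0$.

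Now let $L>0$ and set $\mathcal A=\int(Es-\frac L2-Y)_+^{1/2}ds$. Then $T=-2\sqrt2\,\partial_L\mathcal A$. The substitution $q=s^2$ gives
$$
\partial_E\mathcal A=\frac{\mathcal T(-L/2)}{4\sqrt2},
$$
where $\mathcal T(h)$ is the period at energy $h$ in the potential $V(q)=Y(\sqrt q)-E\sqrt q$. Therefore $\partial_ET=\frac14\mathcal T'(-L/2)$.

We have $V'=(Y'-E)/(2s)$ and $V''=B_E/(4s^3)$. At a zero of $V''$ we find $V'=Y''/2>0$ and $V'''<0$. Where $V''>0$, the function $(V'')^{-2/3}$ is a positive multiple of $qB_E^{-2/3}$, and
$$
q\,\partial_q^2\big(qB_E^{-2/3}\big)=\partial_q\big(q^2\partial_qB_E^{-2/3}\big)=\tfrac13\,\partial_q\big(s^4|Y'''|B_E^{-5/3}\big).
$$
The last expression is positive exactly when \eqref{Sineq} holds with $B_E$ in place of $B_{E_0}$. That inequality is affine in $B$, and it holds for $B=0$ and for $B=B_{E_0}$. Since $0<B_E\le B_{E_0}$, it holds for $B_E$. Theorem \ref{Schaaf} applies.

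{\bf(2)} Write $4Y''=\psi(r):=4\pi\big(\rho(r)+\int_0^1\tau^2\rho(\tau r)\,d\tau\big)$. Then $Y'''=\psi'/(8r)$ and $sY''''=(\psi''-\psi'/r)/16$. So all the quantities in {\bf(S)} converge uniformly on the relevant intervals. The last claim follows from \eqref{T} and from $E=Y[s_-,s_+]$.
\end{proof}

Theorem \ref{twist} follows from Lemma \ref{LemS} and the next result.

\begin{pro}\label{HS}
If {\bf(H)} holds, then $U_0$ satisfies {\bf(S)}.
\end{pro}

\begin{proof}
We drop the index $0$ from $\rho$ and $m$, and set $y=E_0-U_0$, so that $\rho=G(y)$. By {\bf(H1)}, $G$ is $C^1$ on $\R$, and it is smooth with $G',G''>0$ on $(0,\infty)$. The density is nonincreasing, and $\partial_s\rho<0$ at the origin. Hence $Y'''<0$ everywhere.

On $\{y>0\}$ we introduce the classical homology variables, with notation local to this proof:
$$
\xi=\frac{4\pi r^3\rho}m\in(0,3),\qquad\eta=\frac m{ry},\qquad z=\frac{G'}G\,\frac mr,\qquad x=\frac{G''}{G'}\,\frac mr .
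$$
By {\bf(H2)} we have $x\le z$. Direct differentiation gives
\begin{equation}\label{Milne}
r\partial_r\xi=\xi(3-\xi-z),\qquad r\partial_rz=z(\xi-1+z-x).
\end{equation}
Put $X=3-\xi+z\xi$ and $\mathfrak b=4/\eta+\xi-1$. Then
$$
s^4|Y'''|=\frac{r^3mX}8,\qquad B_{E_0}=\frac{m\,\mathfrak b}{4r},\qquad r\partial_rB_{E_0}=-\frac{mX}{4r},
$$
and $r\partial_r(mX)=mz\xi(3+\xi-x)$ by \eqref{Milne}. The function $B_{E_0}$ is positive at the origin and negative on the boundary of the support. So $s_0$ exists, and \eqref{Sineq} is clear at $s=0$ and at $s=s_0$. In between, \eqref{Sineq} says that $s^4|Y'''|B_{E_0}^{-5/3}$ has positive derivative, that is,
$$
3(3-\xi)+z\xi(6+\xi-x)+\frac{5X^2}{3\mathfrak b}>0 .
$$
Since $X^2\ge4(3-\xi)z\xi$, it suffices to show that
\begin{equation}\label{goal}
x\le6+\frac{20(3-\xi)}{3\mathfrak b}\qquad\text{wherever }\mathfrak b>0 .
\end{equation}
This is obvious if $z\le6$.

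\medskip\noindent$\bullet$ {\bf The region $y\ge y_1$.}
If this region is not empty, it is a ball centered at the origin, and $x\ge\frac45z$ on it. By \eqref{Milne}, the function $\mathcal Q=\frac\xi3+\frac z5-1$ satisfies
$$
r\partial_r\mathcal Q\le\Big(\frac z5-\xi\Big)\mathcal Q=-\mathcal Q\;r\partial_r\ln\big(m\rho^{1/5}\big).
$$
So $m\rho^{1/5}\mathcal Q$ is nonincreasing, and it vanishes at the origin. Hence $\mathcal Q\le0$ and $z\le5$.

\medskip\noindent$\bullet$ {\bf The region $0<y<y_1$.}
Here $x\le4\eta$, so $\mathfrak b\le(16+(\xi-1)_+x)/x$. Thus \eqref{goal} holds provided that
$$
(1-\varrho)\,x\le6,\qquad\text{where}\quad\varrho:=\frac{20(3-\xi)}{3\big(16+(\xi-1)_+x\big)} .
$$
Since $m/r^3$ decreases, we have $y(\tau r)-y(r)\ge\frac m{2r}(1-\tau^2)$ for $\tau\in[0,1]$. By the convexity of $G$,
$$
\frac1\xi=\int_0^1\tau^2\,\frac{\rho(\tau r)}{\rho(r)}\,d\tau\ge\int_0^1\tau^2\Big(1+\frac z2(1-\tau^2)\Big)d\tau=\frac{5+z}{15}.
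$$
Recalling that $x\le z$, we distinguish three cases.
\begin{itemize}
\item If $6\le z\le10$, then $\xi\le\frac75$ and $\varrho\ge\frac8{15}$, so $(1-\varrho)x\le\frac{14}3$.
\item If $10\le z\le20$, then $\xi\le1$ and $\varrho\ge\frac56$, so $(1-\varrho)x\le\frac{10}3$.
\item If $z\ge20$, then $\xi\le\frac35$ and $\varrho\ge1$.
\end{itemize}
This proves \eqref{goal}.
\end{proof}

\section{Nash--Moser theory}

We recall three results of Hamilton \cite[Theorems II.3.1.1, III.1.1.1 and III.3.3.1]{Ha}. All the spaces below are tame Fr\'echet spaces. This class contains the Banach spaces and the spaces $\mathcal X$.

\begin{theo}\label{Ham}
\begin{enumerate}
\item If a smooth tame family of linear maps has a continuous and tame family of inverses, then the family of inverses is smooth tame.
\item If the derivative of a smooth tame map is invertible on an open set, with a smooth tame family of inverses, then the map is locally invertible there, and its local inverses are smooth tame.
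\item Let $\cE(Z,m)$ be smooth tame on an open set, with $\cE(Z_*,m_*)=0$. Assume that there are smooth tame maps $\mathcal R(Z,m)\varphi$, linear in $\varphi$, and $\mathcal M(Z,m)\{\cdot,\cdot\}$, bilinear, such that
$$
\partial_Z\cE(Z,m)\,\mathcal R(Z,m)\varphi=\varphi+\mathcal M(Z,m)\{\cE(Z,m),\varphi\}.
$$
Then there is a smooth tame map $m\mapsto Z(m)$, defined near $m_*$, with $\cE(Z(m),m)=0$.
\end{enumerate}
\end{theo}

Thanks to the gain in \eqref{gain}, invertibility has to be checked at one point only. Set $\ell_0=\frac{13}4$, and let $H^\ell$ denote the closure of $\mathcal X$ for the norm $\|\cdot\|_\ell$.

\begin{lem}\label{Fred}
Let $\mathcal K(m,\mu)$ be a smooth tame family of linear operators on $\mathcal X$, where $\mu$ lies in a Banach space. Assume that \eqref{gain} holds uniformly near $(m_*,\mu_*)$.
\begin{enumerate}
\item $\mathcal K$ is compact on $H^{\ell_0}$ and depends continuously on $(m,\mu)$ in the operator norm. The kernel of $\Id-\mathcal K$ is contained in $\mathcal X$.
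\item If $\Id-\mathcal K(m_*,\mu_*)$ is injective on $\mathcal X$, then $\Id-\mathcal K(m,\mu)$ has a smooth tame family of inverses near $(m_*,\mu_*)$.
\item Assume in addition that $\Id-\mathcal K=\partial_m\Psi$, where $\Psi$ is smooth tame and $\Psi(m_*,\mu_*)=0$. Then near $(m_*,\mu_*)$ the zero set of $\Psi$ is the graph of a smooth map $\mu\mapsto m(\mu)$.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf(1)} For each $\ell$ in \eqref{gain}, $\mathcal K$ maps $H^{\ell-1/8}$ to $H^\ell$. So $\Id-\mathcal K$ is Fredholm of index zero on $H^\ell$. As $\ell$ grows, the dimension of the kernel cannot increase. The dimension of the cokernel cannot decrease, because the embeddings are dense. Hence both are constant, and the kernel consists of smooth functions.

Let $\mathcal K$ and $\mathcal K'$ correspond to $(m,\mu)$ and $(m',\mu')$. Split $h$ with a smoothing operator at frequency $n$. Use \eqref{gain} for the high part, and the tameness of the derivative of the family for the low part. For some fixed $d'$ this gives
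$$
\|(\mathcal K-\mathcal K')h\|_{\ell_0}\le C\Big(n^{-1/8}+n^{d'}\big(\|m-m'\|_{d'}+\|\mu-\mu'\|\big)\Big)\|h\|_{\ell_0},
$$
which proves the continuity.

{\bf(2)} By (1), $\Id-\mathcal K$ is uniformly invertible on $H^{\ell_0}$ near $(m_*,\mu_*)$. It is then injective, hence invertible, on each $H^\ell$. Let $(\Id-\mathcal K)h=\varphi$. We use \eqref{gain} and absorb $\|h\|_{\ell-1/8}$ by interpolation. This gives
$$
\|h\|_\ell\le C_\ell\big(\|\varphi\|_\ell+(1+\|m\|_{\ell+d})\|\varphi\|_{\ell_0}\big).
$$
The family of inverses is thus tame, and it is continuous by the resolvent identity. Apply Theorem \ref{Ham}-(1).

{\bf(3)} Apply Theorem \ref{Ham}-(2) to $(m,\mu)\mapsto(\Psi(m,\mu),\mu)$.
\end{proof}

\end{document}
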